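# Counting integral Hitchin representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a closed surface of genus $g\ge2$. We count the mapping class group orbits of Hitchin representations $\pi_1(S)\to\mathrm{SL}_n(\mathbb Z)$ of area at most $T$. Their number is at most $e^{C\sqrt T}$. If $n$ is odd and $g$ is large, or if $n=3$ and $g$ is arbitrary, it is also at least $e^{c\sqrt T}$. The main step is the construction, for every odd $n\geq5$, of non-constant Hitchin representations with coefficients in $\mathbb Z[t]$.

## Introduction

### 0.1. Examples of integral Hitchin representations

Let $S$ be a closed oriented surface of genus $g\ge 2$. A representation $\pi_1(S)\to \mathrm{SL}_n(\mathbb R)$ is *Fuchsian* if, projectively, it is the holonomy of a hyperbolic structure composed with the irreducible representation of $\mathrm{PSL}_2(\mathbb R)$. It is *Hitchin* if it can be deformed continuously to a Fuchsian one. The projective conjugacy classes of these representations form the Hitchin component [Hit92], on which $\mathrm{Mod}(S)=\mathrm{Out}(\pi_1S)$ acts. A point of this component is *integral* if it has a representative with values in $\mathrm{SL}_n(\mathbb Z)$.

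The simplest examples come from the triangle group $(2,4,6)$. Its Cartan matrix can be chosen integral, so it preserves an integral ternary quadratic form. Its action on harmonic polynomials gives integral Fuchsian representations in every odd dimension. Kac and Vinberg [KV67] found the first non-Fuchsian examples, for $n=3$.

Long, Reid and Thistlethwaite [LRT11] found infinitely many integral points for $n=3$, in an explicit family depending polynomially on one parameter. Long and Thistlethwaite [LT18] computed similar families for $n=4,5$. For arbitrary odd $n$, infinite families have been obtained by bending along closed curves with integral matrices; see [LT24] and [Wie18, Theorem 24].

In her ICM address, Wienhard posed the problem of counting integral points modulo the mapping class group [Wie18, after Theorem 24]. We know of no earlier determination of their order of growth, even for $n=3$.

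### 0.2. Description of the main results

Let $X$ be the symmetric space of $\mathrm{SL}_n(\mathbb R)$. The *area* $A(\rho)$ of a Hitchin representation is the infimum of the energy $\frac12\int_S|df|^2$ over all conformal structures on $S$ and all $\rho$-equivariant Lipschitz maps $f:\widetilde S\to X$. It is the least area of an equivariant minimal surface [Lab08], and it is $\mathrm{Mod}(S)$-invariant. Let $N_{n,g}(T)$ be the number of $\mathrm{Mod}(S)$-orbits of integral points of area at most $T$.

**Theorem A** (Theorem 2.1 and Corollary 6.3). *For all $n\ge3$ and $g\ge2$ there is $C$ such that $N_{n,g}(T)\le e^{C\sqrt T}$ for $T\geq 1$. For every odd $n\ge3$ there is $g(n)$, with $g(3)=2$, such that for $g\ge g(n)$*
$$\log N_{n,g}(T)\asymp\sqrt T\qquad (T\to\infty).$$

Bending along fixed curves with integral matrices cannot account for this growth: in the proof of the upper bound, it contributes only a power of $T$. The lower bound comes from the next result.

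**Theorem B** (Theorem 5.1). *Let $n\ge3$ be odd and $g\ge g(n)$. There is a representation $\rho_t:\pi_1(S)\to\mathrm{SL}_n(\mathbb Z[t])$ which is Hitchin for every real $t$ and whose character is not constant in $t$.*

For $n=3$ this is the family of [LRT11]. For $n\ge5$ we give a uniform construction. We deduce two further statements.

**Theorem C** (Theorem 7.1). *For every $g\ge2$, the number of unmarked convex projective surfaces of genus $g$ with integral holonomy and Hilbert area at most $T$ lies between $e^{c\sqrt T}$ and $e^{C\sqrt T}$ for large $T$, where $c,C>0$.*

**Theorem D** (Theorem 7.2). *Let $n\geq 3$ be odd and $g\ge g(n)$. There is $c>0$ such that, for large $H$, the group $\mathrm{SL}_n(\mathbb Z)$ contains at least $H^c$ Zariski dense surface subgroups of genus $g$, pairwise non-conjugate in $\mathrm{GL}_n(\mathbb R)$, each generated by $2g$ matrices with entries bounded by $H$.*

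We do not prove a lower bound for even $n\ge6$, and we do not determine the constants in the exponents.

Section 1 collects properties of Hitchin representations, and Section 2 proves the upper bound.

The next three sections prove Theorem B. In Section 3 we use the cluster structure of a Grassmannian to find a polynomial relation between transvections whose centres are the vertices of a convex polygon. In Section 4 we realise any rational convex polygon by fixed vectors of an integral Hitchin representation. In Section 5 we bend this representation along a graph, using the relation at a vertex.

Section 6 shows that a polynomial family meets each orbit only a few times, which gives the lower bound. Section 7 contains the applications.

## 1. Hitchin representations

We regard $X$ as the space of Euclidean norms of covolume one on $\mathbb R^n$. Its metric is normalised so that two norms at distance $r$ differ by a factor of at most $e^r$. The letters $c,C$ denote positive constants independent of $T$, $H$ and the representation being counted.

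**Fact 1.1.** *Let $\rho$ be a Hitchin representation.*

1. *It is faithful. For $\gamma\ne1$, the eigenvalues of $\rho(\gamma)$ are real, with distinct moduli $\lambda_1>\dots>\lambda_n$.*
2. *If $\gamma$ and $\delta$ do not commute, the attracting line of $\rho(\delta)$ has no zero coordinate in an eigenbasis of $\rho(\gamma)$.*
3. *There is a geodesic current $\mu$ without atoms such that $i(\mu,\gamma)=\ell_\rho(\gamma):=\log(\lambda_1/\lambda_n)$ for all $\gamma\neq1$.*

The first two points are due to Labourie [Lab06]; the second is a case of the Frenet property of the limit curve. For the third, see Martone and Zhang [MZ19].

**Lemma 1.2.** *If $\rho$ is Hitchin and $\gamma,\delta$ do not commute, then $\rho(\langle\gamma,\delta\rangle)$ acts irreducibly on $\mathbb C^n$.*

*Proof.* An invariant subspace $W$ is a sum of eigenlines of $\rho(\gamma)$, and also a sum of eigenlines of $\rho(\delta)$. If it contains the attracting line of $\rho(\delta)$, then $W=\mathbb C^n$ by Fact 1.1(2). Otherwise its annihilator contains the attracting line of $\delta^{-1}$ in the contragredient representation. That representation is Hitchin too, so $W=0$. ∎

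**Lemma 1.3.** *There is $c_0=c_0(n)>0$ such that every matrix of $\mathrm{GL}_n(\mathbb Z)$ whose eigenvalues are real and not all $\pm1$ has spectral radius at least $e^{c_0}$.*

*Proof.* The determinant is $\pm1$, so the spectral radius exceeds $1$. Only finitely many integral characteristic polynomials have spectral radius at most $2$. ∎

In particular, if $\rho$ is integral and Hitchin and $\gamma\ne1$, then $\ell_\rho(\gamma)\ge c_0$, and $\rho(\gamma)$ moves every point of $X$ by at least $c_0$.

## 2. The upper bound

**Theorem 2.1.** *There is $C=C(n,g)$ such that $N_{n,g}(T)\le e^{C\sqrt T}$ for $T\ge1$.*

We cut the surface into pairs of pants. The first lemma will count the restrictions to the pants, and the second the gluings.

**Lemma 2.2.** *Let $P,Q\in\mathrm{SL}_n(\mathbb Z)$ generate an irreducible group and move a point $x\in X$ by at most $R\geq1$. There is a basis of $\mathbb Z^n$ in which $x$ differs from the standard norm by a factor of at most $e^{CR}$.*

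*Proof.* Let $m_1\le\dots\le m_n$ be the successive minima of $\mathbb Z^n$ for $x$. If $m_{i+1}>e^Rm_i$, the lattice vectors of norm at most $m_i$ span an invariant subspace of dimension $i$. This is excluded, so $m_n\le e^{nR}m_1$. By Minkowski's second theorem, $m_1\cdots m_n\asymp1$. A reduced basis therefore has the required property. ∎

**Lemma 2.3.** *Let $P\in\mathrm{SL}_n(\mathbb Z)$ have distinct real eigenvalues, and let $R\ge1$. At most $(CR)^n$ elements of $\mathrm{GL}_n(\mathbb Z)$ commute with $P$ and have, together with their inverses, norm at most $e^R$.*

*Proof.* The centraliser is diagonal in an eigenbasis of $P$. Taking logarithms of the moduli of the eigenvalues maps it homomorphically to $\mathbb R^n$, with kernel of order at most $2^n$. The image is $c_0$-separated by Lemma 1.3. The elements in question map into $[-R,R]^n$. ∎

*Proof of Theorem 2.1.* Let $\rho$ be integral with $A(\rho)\le T$. Choose a hyperbolic metric on $S$ and an equivariant harmonic map $f$ of energy at most $2T$; the harmonic map exists by [Cor88]. We view $\rho$ as a local system of lattices and $f$ as a norm on each fibre.

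By Bers' theorem and the collar lemma [Bus92], $S$ is the union of $3g-3$ annuli, possibly reduced to circles, and $2g-2$ pairs of pants with the following properties. The pants are uniformly bi-Lipschitz to a fixed model, and the injectivity radius of $S$ on them is at least $c$. There are finitely many combinatorial types of such decompositions.

*The pants.* The Bochner formula gives $\Delta|df|^2\ge-2|df|^2$. By the mean value inequality, $|df|\le C\sqrt T$ on the pants. Give each pair of pants the base point and the two generating loops of the model. By Lemmas 1.2 and 2.2, the lattice at the base point has a basis in which $f$ is within a factor $e^{C\sqrt T}$ of the standard norm. In these bases, the generators have entries at most $e^{C\sqrt T}$. Hence there are at most $e^{C\sqrt T}$ possibilities for all these matrices.

*The annuli.* Write an annulus conformally as $[0,m]\times\mathbb R/\mathbb Z$. Each circle has $f$-length at least $c_0$, so $mc_0^2\le4T$ by the Cauchy–Schwarz inequality. By the same inequality, some segment $[0,m]\times\{\theta\}$ has $f$-length at most $\sqrt{4mT}\le 4T/c_0$.

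Extend this segment to a path of $f$-length at most $CT$ between the base points on the two sides. Parallel transport along it is a matrix $G\in\mathrm{GL}_n(\mathbb Z)$ with $\|G^{\pm1}\|\le e^{CT}$. It conjugates one boundary matrix to the other, and both of these are already fixed. Two possible values of $G$ thus differ by an element of a centraliser. By Lemma 2.3 there are at most $(CT)^n$ values.

Up to Dehn twists, the chosen paths are those of a fixed model for the combinatorial type. The matrices above therefore determine $\rho$ up to conjugation and $\mathrm{Mod}(S)$. There are at most $e^{C\sqrt T}(CT)^{n(3g-3)}$ choices in all. ∎

## 3. A relation between transvections

A *transvection with centre $v$* is a matrix $1+v\otimes w$, where $w$ is a linear form with $w(v)=0$. We allow $w=0$.

**Definition.** A *polynomial relation* on vectors $v_1,\dots,v_k\in\mathbb Q^n$ is a family of transvections $\tau_i\in\mathrm{SL}_n(\mathbb Q[t])$ with centres $v_i$, not all trivial, such that
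$$\tau_i(0)=1\quad\text{and}\quad\tau_1\tau_2\cdots\tau_k=1 .$$

The existence of such a relation is unaffected by rescaling the $v_i$ or applying an element of $\mathrm{GL}_n(\mathbb Q)$. We call a matrix *convex* if its maximal minors are positive, and *totally positive* if all its minors are positive. The aim of this section is the following statement.

**Proposition 3.1.** *For every $n\ge4$, there is a totally positive rational $n\times(n+5)$ matrix whose columns carry a polynomial relation.*

### 3.1. A polynomial family of convex polygons

**Lemma 3.2.** *There is a $4\times9$ matrix over $\mathbb Q[t]$, convex for every real $t$, whose nine cyclically consecutive maximal minors equal $1$ and whose maximal minors are not all constant.*

*Proof.* By Scott's theorem [Sco06], the homogeneous coordinate ring of $\mathrm{Gr}(4,9)$ is a cluster algebra. Its frozen variables are the cyclically consecutive minors, and the other maximal minors are cluster variables. In the seed indexed by rectangles, the mutable vertices are the pairs $(i,j)$ with $1\le i\le3$ and $1\le j\le4$. The arrows between them are
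$$(i,j)\to(i+1,j),\qquad(i,j)\to(i,j+1),\qquad(i+1,j+1)\to(i,j).$$

We first find a seed with a triple arrow. Put
$$a=(2,3),\ b=(3,3),\ c=(3,2),\ d=(2,1),\ e=(1,1),\ f=(1,2),\ p=(2,4).$$
The full subquiver on these vertices is
$$a\to b\leftarrow c\to d\leftarrow e\to f\leftarrow a\to p .$$
Mutation commutes with restriction to a full subquiver containing the mutated vertex. We may therefore compute as follows.

- Mutate at $c,b,d$ in this order, and forget $b,d$. This leaves $a\to c\leftarrow e\to f\leftarrow a\to p$.
- Mutate at $e,c,f$, and forget $c,f$. This leaves $e\leftleftarrows a\to p$.
- Mutate at $e$, then at $a$. This gives $p\to a\rightrightarrows e\rightrightarrows p$.
- Mutate at $e$. There are now $4-1=3$ arrows from $a$ to $p$.

In the resulting seed, let $x,y$ be the variables at $a,p$. Set every other variable of the seed, frozen or not, equal to $1$. The two exchange relations become $xx'=1+y^3$ and $yy'=1+x^3$. Now put
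$$x=\tfrac12(t^2+t+1),\qquad y=\tfrac12(t^2-t+1).$$
Then $(x-y)^2-(x+y)+1=0$, that is, $y^2-y+1=x(1+2y-x)$. Hence
$$x'=(1+y)(1+2y-x),\qquad y'=(1+x)(1+2x-y).$$

At a complex zero of $x$ we have $y^2-y+1=0$, so neither $y$ nor $x'$ vanishes. The same holds with $x$ and $y$ exchanged. Thus, at every $t\in\mathbb C$, one of the pairs $(x,y)$, $(x',y)$, $(x,y')$ consists of non-zero numbers.

By the Laurent phenomenon [FZ02], each maximal minor is a Laurent polynomial in each of these pairs. It is therefore a rational function of $t$ without poles, hence an element of $\mathbb Q[t]$. It is positive for real $t$, because $x,y>0$ and exchange relations involve no subtraction. The minors are not all constant, because $x$ is a polynomial in them.

Finally, take the representative whose first four columns form the identity matrix. Its entries are maximal minors up to sign, so they are polynomials. ∎

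**Lemma 3.3.** *There is a convex rational $4\times9$ matrix whose columns carry a polynomial relation.*

*Proof.* We use the moving frame of a polygon, as in the theory of friezes [MOST14]. Let $x_1(t),\dots,x_9(t)$ be the columns given by Lemma 3.2, and put $x_{j+9}=-x_j$. Each matrix $F_j=(x_j,\dots,x_{j+3})$ has determinant $1$. Set $g_j=F_j(t)F_j(0)^{-1}$, so that $g_{j+9}=g_j$.

The matrix $g_j^{-1}g_{j+1}$ has determinant $1$ and fixes $x_{j+1}(0),x_{j+2}(0),x_{j+3}(0)$. Let $v_j$ be a linear form vanishing on these three vectors. The inverse transpose $\tau_j$ of $g_j^{-1}g_{j+1}$ is then a transvection with centre $v_j$. We have $\tau_j(0)=1$ and $\tau_1\cdots\tau_9=1$. If all the $\tau_j$ were trivial, the $g_j$ would be equal, and all maximal minors would be constant.

Up to scaling and a cyclic shift, $(v_1,\dots,v_9)$ is the twist of the matrix $(x_1(0),\dots,x_9(0))$. The twist of a convex matrix is convex, by Marsh and Scott [MS16]. ∎

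### 3.2. Raising the dimension

We use three standard operations on rational convex matrices.

(a) A column can be appended to a convex $r\times k$ matrix without losing convexity. Take $x_{k+1}=\sum_{i=0}^{r-1}(-\varepsilon)^ix_{k-i}$ with $\varepsilon>0$ small. Symmetrically, a column can be added on the left.

(b) Every convex $r\times k$ matrix is obtained from a convex $(r+1)\times(k+1)$ matrix by reducing modulo the first column. This is (a) applied to the Gale dual, that is, to the kernel with alternate signs changed.

(c) A convex $r\times k$ matrix is totally positive in a suitable rational basis. Append $r$ columns by (a), and use the basis $\big((-1)^{r-i}x_{k+r+1-i}\big)_{1\le i\le r}$. Every minor then becomes a ratio of two maximal minors.

*Proof of Proposition 3.1.* Apply (b) $n-4$ times to the matrix of Lemma 3.3. We obtain a convex matrix $(u_1,\dots,u_{n-4},v_1,\dots,v_9)$. If $U$ is the span of the $u_l$, the images of the $v_j$ in $\mathbb Q^n/U$ carry a polynomial relation.

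Lift its transvections to $\tau_j=1+v_j\otimes w_j$, where $w_j$ vanishes on $U$. The product $\tau_1\cdots\tau_9$ is trivial on $U$ and on $\mathbb Q^n/U$. It therefore equals $1+\sum_l u_l\otimes y_l$, where the $y_l$ are polynomial in $t$, vanish on $U$, and are zero at $t=0$. Hence
$$\prod_l(1-u_l\otimes y_l)\cdot\tau_1\cdots\tau_9=1 .$$
We conclude by (c). ∎

## 4. Bending

In this section $\Gamma$ denotes a torsion-free cocompact subgroup of $\mathrm{PSL}_2(\mathbb R)$. An *axis* is the axis in $\mathbb H^2$ of a non-trivial element, and $\Gamma_L$ is the stabiliser of an axis $L$. Passing to a subgroup of finite index does not change the set of axes.

### 4.1. Bending along a graph

The following is a form of the bending construction of Thurston and of Johnson and Millson [JM87].

Let $\rho$ be a representation of $\Gamma$, and let $\mathcal G\subset\mathbb H^2$ be a locally finite $\Gamma$-invariant graph. Edges may be complete geodesics. Attach to each co-oriented edge $e$ an invertible matrix $j(e)$, subject to three conditions:

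- reversing the co-orientation inverts $j(e)$;
- $j(\gamma e)=\rho(\gamma)j(e)\rho(\gamma)^{-1}$ for all $\gamma\in\Gamma$;
- the ordered product of the labels around each vertex is $1$.

Fix a component $R_0$ of $\mathbb H^2\setminus\mathcal G$. For a component $R$, let $Z(R)$ be the ordered product of the labels crossed by a path from $R_0$ to $R$. It does not depend on the path, since $\mathbb H^2$ is simply connected. We have $Z(\gamma R)=Z(\gamma R_0)\rho(\gamma)Z(R)\rho(\gamma)^{-1}$. It follows that
$$\rho^j(\gamma)=Z(\gamma R_0)\rho(\gamma)$$
is a representation, and that
$$\rho^j(\gamma)=Z(R)\rho(\gamma)Z(R)^{-1}\quad\text{whenever }\gamma R=R.\tag{1}$$

The next lemma provides embedded graphs.

**Lemma 4.1.** *Let $L_1,\dots,L_r$ be disjoint axes and $D\subset\mathbb H^2$ a compact set. There is a finite-index subgroup $\Gamma_1\subset\Gamma$ such that, for $\gamma\in\Gamma_1$:*

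- *$\gamma D$ meets $D$ only if $\gamma=1$;*
- *$\gamma D$ meets $L_i$ only if $\gamma\in\Gamma_{L_i}$;*
- *$\gamma L_i$ meets $L_j$ only if $i=j$ and $\gamma\in\Gamma_{L_i}$.*

*Proof.* The elements violating these conditions form finitely many double cosets of trivial or cyclic subgroups, none of which contains $1$. Such double cosets are closed in the profinite topology, by Niblo [Nib92]. ∎

### 4.2. Bending by a rational matrix

Bending by a rational matrix usually destroys integrality. We restore it in a finite cover, by alternating two kinds of pieces as in the hybrid construction of Gromov and Piatetski-Shapiro [GPS88].

**Lemma 4.2.** *Let $\rho:\Gamma\to\mathrm{SL}_n(\mathbb Z)$ be Hitchin, and let $L_0,\dots,L_r$ be disjoint axes. Call the two sides of $L_0$ near and far. Let $z\in\mathrm{GL}_n(\mathbb Q)$ commute with $\rho(\Gamma_{L_0})$ and have positive eigenvalues. There are a finite-index subgroup $\Gamma'\subset\Gamma$ and a Hitchin representation $\rho':\Gamma'\to\mathrm{SL}_n(\mathbb Z)$ such that, on $\Gamma'_{L_i}$,*
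$$\rho'=\rho\ \text{ if $i=0$ or $L_i$ is on the near side},\qquad\rho'=z\rho z^{-1}\ \text{ if $L_i$ is on the far side}.$$
*Moreover, $\rho'$ is joined to $\rho|_{\Gamma'}$ by a path of representations which is constant on $\Gamma'_{L_i}$ for each $L_i$ on the near side.*

*Proof.* Let $D$ be a union of segments joining a point of $L_0$ to the other axes. Take $\Gamma_1$ as in Lemma 4.1. After intersecting it with a congruence subgroup, we may assume that $z\rho(\Gamma_1)z^{-1}\subset\mathrm{SL}_n(\mathbb Z)$.

The $\Gamma_1$-translates of $L_0$ are disjoint. Each $L_i$ with $i\geq1$ lies in one of the two complementary regions adjacent to $L_0$. Colour the regions alternately white and black, with the near region $R_0$ white. Let $\Gamma'\subset\Gamma_1$ be the subgroup preserving the colours.

For $\gamma\in\Gamma_1$, label the crossing of $\gamma L_0$ from white to black by $\rho(\gamma)z\rho(\gamma)^{-1}$. This labelling is $\Gamma'$-equivariant. Let $\rho'$ be the bent representation. A path between two white regions crosses an even number of lines, and two successive crossings contribute a factor
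$$\rho(\gamma)\cdot z\rho(\gamma^{-1}\gamma')z^{-1}\cdot\rho(\gamma')^{-1}\in\mathrm{SL}_n(\mathbb Z).$$
So $\rho'$ is integral. Its values on the stabilisers are given by (1). Replacing $z$ by $z^s$, for $0\le s\le1$, gives the required path and shows that $\rho'$ is Hitchin. ∎

### 4.3. Prescribing fixed vectors

From now on $n$ is odd. The orientation-preserving triangle group $(2,4,6)$ contains a genus two surface group $\Gamma_0$ [EEK82]. Let $\iota:\Gamma_0\to\mathrm{SL}_n(\mathbb Z)$ be the Fuchsian representation of §0.1. Fix a non-separating simple closed geodesic $e$ on $S_0=\mathbb H^2/\Gamma_0$.

**Proposition 4.3.** *Let $v_1,\dots,v_k$ be the columns of a totally positive rational matrix with $n$ rows. There exist a finite-index subgroup $\Gamma\subset\Gamma_0$, a Hitchin representation $\rho:\Gamma\to\mathrm{SL}_n(\mathbb Z)$, a matrix $B\in\mathrm{GL}_n(\mathbb Q)$, and disjoint axes $E,L_1,\dots,L_k$, with the following properties.*

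1. *The axes bound a common region of $\mathbb H^2$, in this cyclic order.*
2. *The group $\rho(\Gamma_{L_i})$ fixes $Bv_i$.*
3. *The axis $E$ covers $e$, and $\rho$ is joined to $\iota|_\Gamma$ by a path of representations which is constant on $\Gamma_E$.*

We first inscribe the polygon in a piecewise Veronese curve. Call a matrix *admissible* if its entries in positions $(i+1,i)$ are positive and all its other entries are zero. Write $e_1$ for the first basis vector.

**Lemma 4.4.** *Let $v_1,\dots,v_k$ be the columns of a totally positive real matrix. There are admissible matrices $Y_1,\dots,Y_p$ and indices $j(1)<\dots<j(k)$ such that $v_i$ is proportional to*
$$\exp(Y_1)\cdots\exp(Y_{j(i)-1})\exp(\tfrac12Y_{j(i)})\,e_1 .$$

*Proof.* We use Whitney's reduction [Whi52]. Write the matrix as $(a\,|\,M)$, and rescale so that $a_1=1$. For a vector $a'$ close to $e_1$ with $a'_1=1$, let $R(a')$ be the operation subtracting
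$$s_i=(a_{i+1}-a'_{i+1})/a_i>0$$
times the original row $i$ from row $i+1$, for every $i$. Then $R(a')a=a'$. The inverse $R(a')^{-1}$ is a product of elementary matrices $1+s_iE_{i+1,i}$. Each of these is a limit of exponentials of admissible matrices.

The matrix $R(e_1)M$ is totally positive. By Fekete's criterion, it suffices to check minors with consecutive rows and columns. Those starting in row $1$ are minors of $M$. A minor with rows $i+1,\dots,i+r$ equals $a_i^{-1}$ times a minor of $(a\,|\,M)$ with rows $i,\dots,i+r$.

Choose $a'$ with positive entries and very small ratios $a'_{i+1}/a'_i$. Then choose a product $P$ of exponentials of admissible matrices, very close to $R(a')^{-1}$. The vector $a''=P^{-1}a$ has first entry $1$, positive entries and small ratios. Hence $a''=\exp(\frac12Y)e_1$, where $Y$ is the small admissible matrix with entries $2i\,a''_{i+1}/a''_i$.

By continuity, $\exp(-Y)P^{-1}M$ is totally positive. We apply the same argument to this matrix, which has one column fewer. ∎

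*Proof of Proposition 4.3.* Identify $\partial\mathbb H^2$ with $\mathbb R\cup\{\infty\}$. Choose a real basis in which the Veronese curve of $\iota$ is $\nu(x)=\exp(xY)e_1$, where $Y$ is the admissible matrix with entries $1$. Total positivity is an open condition. So there is a rational $B$ for which the vectors $Bv_i$ form a totally positive matrix in this basis. We rename them $v_i$ and apply Lemma 4.4.

*Step 1: real bending.* Choose positive diagonal matrices $d_j$ with $d_jYd_j^{-1}=Y_j$, and put $d_0=1$. Define
$$z_j=\exp((j-1)Y)\,d_{j-1}^{-1}d_j\,\exp(-(j-1)Y),\qquad Z_j=z_1\cdots z_j .$$
By induction, $Z_j=\exp(Y_1)\cdots\exp(Y_{j-1})\,d_j\exp(-(j-1)Y)$. Therefore $v_i$ is proportional to $Z_{j(i)}\nu(j(i)-\frac12)$. The matrix $z_j$ is positive and diagonal in the eigenbasis associated with the geodesic from $j-1$ to $\infty$.

*Step 2: caps.* Pairs of endpoints of axes are dense in $\partial\mathbb H^2\times\partial\mathbb H^2$. Choose an axis $C_i$ whose endpoints lie in $(j(i)-1,j(i))$ and enclose $j(i)-\frac12$. Choose an axis $L_i$ whose endpoints lie strictly between those of $C_i$. Let $u_i$ be a non-zero rational vector fixed by $\iota$ on the stabiliser of $L_i$; it exists because $n$ is odd. Also choose a lift $E$ of $e$ with negative endpoints.

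Up to sign, $u_i$ and $\nu(j(i)-\frac12)$ lie in the same open orthant $O_i$ of an eigenbasis for $C_i$. To see this, move $C_i$ to the geodesic $(0,\infty)$ and use binary forms in $\xi,\eta$. The two vectors become
$$\big((\xi+s\eta)(\xi+s'\eta)\big)^{(n-1)/2}\quad\text{and}\quad(\xi+s''\eta)^{n-1},\qquad s,s',s''>0 .$$

*Step 3: rational approximation.* Approximate the geodesics $(j-1,\infty)$ by disjoint axes $K_j$ with endpoints close to $j-1$ and $r_j$, where $r_1>\dots>r_p$ are large. Approximate $z_j$ by a rational matrix $\tilde z_j$ with positive eigenvalues which commutes with $\iota$ on the stabiliser of $K_j$. This is possible because that commutant is an algebra defined over $\mathbb Q$.

Put $\tilde Z_j=\tilde z_1\cdots\tilde z_j$. For close enough approximations, all our axes are disjoint, $C_i$ is separated from $E$ by exactly $K_1,\dots,K_{j(i)}$, and $\tilde Z_{j(i)}^{-1}v_i\in\pm O_i$.

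The rational vector $u_i$ is cyclic for the holonomy of $C_i$. So there is a rational polynomial $y_i$ in this holonomy with $y_iu_i=\tilde Z_{j(i)}^{-1}v_i$. After changing the sign of $u_i$ if necessary, the eigenvalues of $y_i$ are positive.

*Step 4: integral bending.* Apply Lemma 4.2 repeatedly to the family of all these axes, always with $E$ on the near side. Bend first along $K_1,\dots,K_p$, using $\tilde Z_{j-1}\tilde z_j\tilde Z_{j-1}^{-1}$ along $K_j$. Then bend along each $C_i$, using $\tilde Z_{j(i)}y_i\tilde Z_{j(i)}^{-1}$.

On the stabiliser of $L_i$, the final representation is the conjugate of $\iota$ by $\tilde Z_{j(i)}y_i$. It therefore fixes $v_i$. Property 3 follows from the last assertion of Lemma 4.2. ∎

## 5. Polynomial families

**Theorem 5.1.** *For every odd $n\ge3$ there is $g(n)$, with $g(3)=2$, such that the following holds for $g\ge g(n)$. There is a representation $\rho_t:\pi_1(S)\to\mathrm{SL}_n(\mathbb Z[t])$, Hitchin for all real $t$, and an element $\gamma$ such that $\operatorname{tr}\rho_t(\gamma)$ is not constant.*

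### 5.1. The case $n=3$

Long, Reid and Thistlethwaite [LRT11] give a family of Hitchin representations of the triangle group $(3,3,4)$ into $\mathrm{SL}_3(\mathbb Z[t])$ with non-constant character. This group contains surface groups of every genus $g\ge2$ [EEK82]. An element with non-constant trace has unbounded spectral radius, and so do its powers. These have positive eigenvalues, so the character remains non-constant on every subgroup of finite index.

### 5.2. The case $n\ge5$

Apply Proposition 4.3 to the matrix of Proposition 3.1. We obtain $\rho:\Gamma\to\mathrm{SL}_n(\mathbb Z)$ and axes $E,L_1,\dots,L_k$. The stabiliser of $L_i$ fixes a vector $v_i$, and these vectors carry a polynomial relation $\tau_i=1+v_i\otimes w_i(t)$. Fix an index $m$ with $\tau_m\ne1$.

*The graph.* Choose two further axes in the gap at infinity just before $L_m$, and two in the gap just after it. We call them auxiliary, and choose them so that all the axes are disjoint and bound a common convex region. Take a point $o$ inside this region. Let $D$ be the union of one geodesic segment from $o$ to each axis. The segment ending on $L_i$ is called the $i$-th *leg*, and its endpoint is $q_i$.

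Replace $\Gamma$ by the subgroup given by Lemma 4.1 for $D$ and all these axes. Let $\mathcal G$ be the union of the $\Gamma$-translates of the legs and of the $L_i$. This is an embedded graph whose vertices are the translates of $o$ and of the $q_i$. If $a_i$ generates $\Gamma_{L_i}$, the edges contained in $L_i$ are the translates of $[q_i,a_iq_i]$. The axis $E$ and the auxiliary axes do not meet $\mathcal G$. Let $R_0$ be the component containing $E$.

*The labels.* Label the $i$-th leg by $\tau_i$, co-oriented in the direction of increasing indices. The condition at $o$ is exactly the relation $\tau_1\cdots\tau_k=1$.

Label the edge $[q_i,a_iq_i]$ by $1+v_i\otimes y_i(t)$, where $y_i(v_i)=0$, and extend the labels equivariantly. Since $\rho(a_i)v_i=v_i$, the three labels at $q_i$ are transvections with centre $v_i$, and they commute. The condition at $q_i$ reads
$$y_i\circ(\rho(a_i)-1)=\pm w_i,$$
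where the sign depends only on orientations. The eigenvalue $1$ of $\rho(a_i)$ is simple. Hence this equation has a unique solution among linear forms vanishing on $v_i$. The solution has coefficients in $\mathbb Q[t]$ and is zero at $t=0$.

By §4.1 we obtain $\rho_t:\Gamma\to\mathrm{SL}_n(\mathbb Q[t])$ with $\rho_0=\rho$. It is Hitchin for every real $t$, by continuity. The entries of the images of a finite generating set have integral constant terms. After replacing $t$ by a suitable integer multiple of itself, $\rho_t$ takes values in $\mathrm{SL}_n(\mathbb Z[t])$.

*The character varies.* Let $\Lambda_-$ and $\Lambda_+$ be the subgroups generated by the stabilisers of the auxiliary axes before and after $L_m$, respectively. They preserve the two components adjacent to the $m$-th leg. By (1), after conjugation by $\tau_1\cdots\tau_{m-1}$,
$$\rho_t=\rho\ \text{ on }\Lambda_-,\qquad\rho_t=\tau_m\rho\,\tau_m^{-1}\ \text{ on }\Lambda_+ .\tag{2}$$
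By Lemma 1.2 and Burnside's theorem, each of $\rho(\Lambda_-)$ and $\rho(\Lambda_+)$ spans the algebra of matrices.

Suppose that $\operatorname{tr}\rho_t(\gamma_-\gamma_+)$ were constant for all $\gamma_\pm\in\Lambda_\pm$. Then $\tau_m\rho(\gamma_+)\tau_m^{-1}=\rho(\gamma_+)$ for all $\gamma_+\in\Lambda_+$. So $\tau_m$ would be scalar, and hence trivial, a contradiction.

*All large genera.* Let $S'=\mathbb H^2/\Gamma$ have genus $g'$. The image $e'$ of $E$ is a simple closed curve covering $e$ with some degree $d$.

For every $r\ge d$ there is a connected cover $S''\to S_0$ of degree $r$ in which $e$ has a non-separating lift $e''$ of degree $d$. Indeed, take standard generators $\alpha_1=e,\beta_1,\alpha_2,\beta_2$. Send $\alpha_1$ to a $d$-cycle, $\alpha_2$ to an $r$-cycle, and both $\beta_i$ to the identity. A lift of $\beta_1$ then crosses $e''$ exactly once.

Cut $S'$ along $e'$ and $S''$ along $e''$, and reglue crosswise. The result is a connected cover of $S_0$ of genus $g'+r$. Since $\rho_t=\iota$ on $\Gamma_E$, the local system $\rho_t$ on $S'$ and the local system $\iota$ on $S''$ glue to a local system over $\mathbb Z[t]$.

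For each real $t$, the representation $\rho_t$ is joined to $\iota|_\Gamma$ by a path constant on $\Gamma_E$. The gluing can be done all along this path, and at its end we obtain a Fuchsian representation. So the glued representation is Hitchin.

Finally, the elements of $\Lambda_\pm$ are represented by loops based at the image of $o$ which avoid $e'$. Thus (2) still holds on the glued surface, and the character is still non-constant. This proves Theorem 5.1, with $g(n)=g'+d$. ∎

## 6. The lower bound

**Proposition 6.1.** *Let $\rho_t:\pi_1(S)\to\mathrm{SL}_n(\mathbb Z[t])$ be a Hitchin family with non-constant character. There is $C$ such that, for all large integers $H$, the representations $\rho_1,\dots,\rho_H$ have area at most $C(\log H)^2$ and meet at least $H/(\log H)^C$ orbits of $\mathrm{Mod}(S)$.*

To separate the orbits we need an intersection estimate. Its analogue for Riemannian metrics with a lower bound on the systole is classical, and the proof is the same.

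**Lemma 6.2.** *If $\rho$ is integral and Hitchin, then any two essential simple closed curves satisfy $i(\alpha,\beta)\le C\,\ell_\rho(\alpha)\,\ell_\rho(\beta)$, with $C=C(n)$.*

*Proof.* Realise $\alpha\ne\beta$ as geodesics of an auxiliary hyperbolic metric. Let $\mu$ be the current of Fact 1.1(3). Give an arc of $\alpha$ the $\mu$-measure of the set of geodesics crossing one of its lifts. This defines a measure on $\alpha$ of total mass $\ell_\rho(\alpha)$. Remove at most $3\ell_\rho(\alpha)/c_0+1$ points so that each remaining open arc has mass at most $c_0/3$. Do the same on $\beta$.

Suppose that an arc of $\alpha$ and an arc of $\beta$ meet twice. Their subarcs between two intersection points form a loop. It is essential, since geodesics form no bigons. Its intersection number with $\mu$ is at most $2c_0/3$, contrary to Lemma 1.3.

So each pair of arcs contributes at most one intersection point, and each removed point contributes at most one. The bound follows, since $\ell_\rho\ge c_0$. ∎

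*Proof of Proposition 6.1.* For $1\le t\le H$, each fixed element of $\pi_1(S)$ moves a base point of $X$ by at most $C\log H$ under $\rho_t$. Fix a triangulation of $S$. Send the vertices of its lift equivariantly into the orbit of the base point, send edges to geodesics, and fill triangles by geodesic cones. By convexity of the distance in $X$, this map is $C\log H$-Lipschitz. Hence $A(\rho_t)\le C(\log H)^2$.

Fix a finite filling family $\mathcal A$ of simple closed curves such that every simple closed curve is determined by its intersection numbers with $\mathcal A$ [FLP79]. Suppose that $\rho_{t'}$ is conjugate to $\rho_t\circ\varphi$, where $1\le t,t'\le H$ and $\varphi\in\mathrm{Mod}(S)$. For $\alpha,\beta\in\mathcal A$ we have
$$\ell_{\rho_t}(\varphi\alpha)=\ell_{\rho_{t'}}(\alpha)\le C\log H,\qquad\ell_{\rho_t}(\beta)\le C\log H .$$
By Lemma 6.2, $i(\varphi\alpha,\beta)\le C(\log H)^2$. These intersection numbers determine the curves $\varphi\alpha$, and hence determine $\varphi$ up to a bounded number of choices. So there are at most $(\log H)^C$ possible $\varphi$.

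Given $t$ and $\varphi$, the value at $t'$ of a fixed non-constant trace polynomial is known up to sign. This leaves a bounded number of $t'$. Each orbit therefore contains $\rho_t$ for at most $(\log H)^C$ values of $t$. ∎

Combining this with Theorem 5.1 completes the proof of Theorem A.

**Corollary 6.3.** *If $n\geq3$ is odd and $g\ge g(n)$, there is $c>0$ such that $N_{n,g}(T)\ge e^{c\sqrt T}$ for large $T$.*

**Remark.** Proposition 6.1 does not use the parity of $n$. It applies in particular to the families of [LT18] for $n=4,5$.

## 7. Applications

### 7.1. Convex projective surfaces

By Choi and Goldman [CG93], the Hitchin representations for $n=3$ are the holonomies of the convex projective structures $\Omega/\rho(\pi_1S)$ on $S$. The *Hilbert area* of such a surface is its total Busemann measure for the Hilbert metric of $\Omega$.

**Theorem 7.1.** *For every $g\ge2$, the number of $\mathrm{Mod}(S)$-orbits of convex projective structures with integral holonomy and Hilbert area at most $T$ lies between $e^{c\sqrt T}$ and $e^{C\sqrt T}$ for large $T$.*

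*Proof.* By Theorem A, it suffices to show that the Hilbert area and $A(\rho)$ agree up to a bounded factor.

The affine sphere over $\Omega$ defines an equivariant minimal immersion $f_\Omega:\Omega\to X$. By Labourie, the infimum $A(\rho)$ is attained by a minimal surface [Lab08], and for $n=3$ that surface is unique [Lab07]. So $A(\rho)$ is the area of $f_\Omega$ on a fundamental domain.

The ratio of this area density to the Busemann density is a positive, projectively invariant function of the pointed domain $(\Omega,x)$. It is continuous, because the affine sphere and its derivatives depend continuously on $\Omega$ [BH13]. By Benzécri's theorem [Ben60], the projective group acts cocompactly on pointed properly convex domains. The ratio is therefore bounded above and below by positive constants. ∎

### 7.2. Thin surface subgroups

**Theorem 7.2.** *Let $n\geq3$ be odd and $g\ge g(n)$. For large $H$, the group $\mathrm{SL}_n(\mathbb Z)$ contains at least $H^c$ Zariski dense subgroups isomorphic to $\pi_1(S)$, pairwise non-conjugate in $\mathrm{GL}_n(\mathbb R)$, each generated by $2g$ matrices with entries bounded by $H$.*

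*Proof.* Take the family of Theorem 5.1. Its generators have entries bounded by $H$ for $1\le t\le H^{c'}$, for some $c'>0$. Faithful representations with conjugate images lie in the same orbit of $\mathrm{Mod}(S)$. By Proposition 6.1, it remains to show that $\rho_t$ is Zariski dense for all but finitely many $t$.

For $n=3$ this is proved in [LRT11]. Let $n\ge5$. By Guichard's classification of Zariski closures, proved in [Sam24], a Hitchin representation of odd dimension which is not Zariski dense preserves a non-degenerate quadratic form.

By Schur's lemma, each group $\rho(\Lambda_\pm)$ preserves at most one such form $Q_\pm$ up to scale. If $\rho_t$ preserves a form, then (2) shows that both $Q_\pm$ exist and that $\tau_m(t)$ carries $Q_+$ to a multiple of $Q_-$. If this happens for $t$ and $t'$, then $\tau_m(t)\tau_m(t')^{-1}$ is a transvection preserving $Q_-$. An orthogonal group contains no non-trivial transvection, so $\tau_m(t)=\tau_m(t')$. Since $\tau_m$ is a non-constant polynomial, only finitely many $t$ are exceptional. ∎

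## References

[Ben60] J.-P. Benzécri, Sur les variétés localement affines et localement projectives, *Bull. Soc. Math. France* 88 (1960).

[BH13] Y. Benoist and D. Hulin, Cubic differentials and finite volume convex projective surfaces, *Geom. Topol.* 17 (2013).

[Bus92] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992.

[CG93] S. Choi and W. Goldman, Convex real projective structures on closed surfaces are closed, *Proc. Amer. Math. Soc.* 118 (1993).

[Cor88] K. Corlette, Flat $G$-bundles with canonical metrics, *J. Differential Geom.* 28 (1988).

[EEK82] A. Edmonds, J. Ewing and R. Kulkarni, Torsion free subgroups of Fuchsian groups and tessellations of surfaces, *Invent. Math.* 69 (1982).

[FLP79] A. Fathi, F. Laudenbach and V. Poénaru, *Travaux de Thurston sur les surfaces*, Astérisque 66–67, 1979.

[FZ02] S. Fomin and A. Zelevinsky, Cluster algebras I: Foundations, *J. Amer. Math. Soc.* 15 (2002).

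[GPS88] M. Gromov and I. Piatetski-Shapiro, Non-arithmetic groups in Lobachevsky spaces, *Publ. Math. IHÉS* 66 (1988).

[Hit92] N. Hitchin, Lie groups and Teichmüller space, *Topology* 31 (1992).

[JM87] D. Johnson and J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in *Discrete Groups in Geometry and Analysis*, Birkhäuser, 1987.

[KV67] V. Kac and È. Vinberg, Quasi-homogeneous cones, *Math. Notes* 1 (1967).

[Lab06] F. Labourie, Anosov flows, surface groups and curves in projective space, *Invent. Math.* 165 (2006).

[Lab07] F. Labourie, Flat projective structures on surfaces and cubic holomorphic differentials, *Pure Appl. Math. Q.* 3 (2007).

[Lab08] F. Labourie, Cross ratios, Anosov representations and the energy functional on Teichmüller space, *Ann. Sci. Éc. Norm. Supér.* 41 (2008).

[LRT11] D. Long, A. Reid and M. Thistlethwaite, Zariski dense surface subgroups in $\mathrm{SL}(3,\mathbb Z)$, *Geom. Topol.* 15 (2011).

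[LT18] D. Long and M. Thistlethwaite, Zariski dense surface subgroups in $\mathrm{SL}(4,\mathbb Z)$, *Exp. Math.* 27 (2018).

[LT24] D. Long and M. Thistlethwaite, Zariski dense surface groups in $\mathrm{SL}(2k+1,\mathbb Z)$, *Geom. Topol.* 28 (2024).

[MOST14] S. Morier-Genoud, V. Ovsienko, R. Schwartz and S. Tabachnikov, Linear difference equations, frieze patterns, and the combinatorial Gale transform, *Forum Math. Sigma* 2 (2014).

[MS16] B. Marsh and J. Scott, Twists of Plücker coordinates as dimer partition functions, *Comm. Math. Phys.* 341 (2016).

[MZ19] G. Martone and T. Zhang, Positively ratioed representations, *Comment. Math. Helv.* 94 (2019).

[Nib92] G. Niblo, Separability properties of free groups and surface groups, *J. Pure Appl. Algebra* 78 (1992).

[Sam24] A. Sambarino, Infinitesimal Zariski closures of positive representations, *J. Differential Geom.* 128 (2024).

[Sco06] J. Scott, Grassmannians and cluster algebras, *Proc. London Math. Soc.* 92 (2006).

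[Whi52] A. Whitney, A reduction theorem for totally positive matrices, *J. Analyse Math.* 2 (1952).

[Wie18] A. Wienhard, An invitation to higher Teichmüller theory, *Proc. ICM 2018*, arXiv:1803.06870.
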